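\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

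\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title{Optimal sieve bounds for rational points on quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05; 11N36, 11P55, 11T23}

\begin{abstract}
The optimal level of the Selberg sieve for rational points on smooth quadrics in $\PP^n$ is determined, for every $n\geq 4$ and for congruence conditions to any fixed power of the primes. When $n$ exceeds an absolute constant, a thin subset of such a quadric is shown to contain $O(B^{n-2+\ve})$ points of height at most $B$. The exponent $n-2$ is best possible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The strength of an upper bound sieve depends on the range of moduli that it can use. For the points of height at most $B$ in projective space, the large sieve handles moduli up to $B^{1/2}$. This leads to the saving of $B^{1/2}$ for thin sets that was found by Cohen \cite{Cohen} and Serre \cite[\S 13]{Serre}. Browning and Loughran \cite{BL} constructed a substitute for the large sieve on quadrics, with a shorter range of moduli. This paper has two aims. The first is to find the true range in their sieve, in every dimension that they consider. The second is to pass beyond this range for the conditions that come from a thin set, and so to reach the correct exponent for thin sets in large dimension.

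Throughout, $X\subset \PP^n_\QQ$ is a smooth quadric with $n\geq 4$, defined by a primitive integral form $F$, and $H$ is the usual height. Thus $X$ has $O(B^{n-1})$ rational points of height at most $B$.

\subsection{The level of the Selberg sieve}

Fix $m\geq 1$ and choose a non-empty set $\Omega_{p^m}\subseteq X(\ZZ/p^m\ZZ)$ for each prime $p$. Put
$$
\cN(\Omega,B)=\#\{x\in X(\QQ): H(x)\leq B,\ x\bmod p^m\in \Omega_{p^m}\text{ for all }p\}
$$
and
$$
\omega_p=1-\frac{\#\Omega_{p^m}}{\#X(\ZZ/p^m\ZZ)},\qquad
G(\xi)=\sum_{q<\xi}\mu^2(q)\prod_{p\mid q}\frac{\omega_p}{1-\omega_p}.
$$
The main result on quadrics in \cite{BL} is Theorem 1.7, which gives
\begin{equation}\label{eq:BL}
\cN(\Omega,B)\ll \frac{B^{n-1}}{G(\xi)}+\xi^{m(n+1)+2+\ve}B^{(n+1)/2+\ve}.
\end{equation}
This is trivial once $\xi$ exceeds $B^{(n-3)/(2m(n+1)+4)}$. Holmes and Rome \cite{HR} have given an analogue for hypersurfaces in many variables. Huang, Schindler and Shute \cite{HSS} have shown that the rational points of $X$ are equidistributed to any single modulus up to $B^{1/2-\ve}$, and that this exponent cannot be increased. A sieve must deal with products of two moduli, and so with a longer range. Our first result is the optimal form of \eqref{eq:BL}.

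\begin{theorem}\label{t:sieve}
Let
$$
\theta_{m,n}=\begin{cases}1/(2m)&\text{if $n\geq 6$,}\\ 1/(2m+1)&\text{if $n\in\{4,5\}$.}\end{cases}
$$
If $0<\theta<\theta_{m,n}$ and $B\geq 2$, then
$$
\cN(\Omega,B)\ll_{X,m,\theta}\frac{B^{n-1}}{G(B^\theta)},
$$
uniformly in $\Omega$. For each $n\geq 4$ and $m\geq 1$ there is a quadric $X$ for which this statement is false for every $\theta>\theta_{m,n}$.
\end{theorem}

Theorem \ref{t:sieve} contains \eqref{eq:BL}. When $m=1$, for example, the useful range of $\xi$ grows from $B^{1/14}$ to $B^{1/3}$ if $n=4$, and from $B^{1/6}$ to $B^{1/2}$ if $n=6$. The smaller level for $n\leq 5$ is forced by linear subspaces of codimension $2$ in $X$.

\subsection{Thin sets}

A subset of $X(\QQ)$ is \emph{thin} if it lies in a finite union of proper closed subsets and of sets $\pi(Y(\QQ))$, where $Y$ is geometrically integral and $\pi:Y\to X$ is dominant and generically finite of degree at least $2$. For a thin set $\Upsilon$ write
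$$
\cN(\Upsilon,B)=\#\{x\in\Upsilon:H(x)\leq B\}.
$$
According to \cite[Thm.~1.8]{BL}, this is $O(B^{n-1-\delta})$ for any $\delta<\frac12-\frac{7}{2(n+4)}$. The proof in \cite[\S 5.2]{BL} produces sieve problems with $m=1$ and $G(\xi)\gg \xi^{1-\ve}$. Hence Theorem \ref{t:sieve} has the following consequence.

\begin{corollary}\label{c:thin}
For any thin set $\Upsilon\subset X(\QQ)$ we have $\cN(\Upsilon,B)\ll B^{n-3/2+\ve}$ if $n\geq 6$, and $\cN(\Upsilon,B)\ll B^{n-4/3+\ve}$ if $n\in\{4,5\}$.
\end{corollary}

In projective space, Serre \cite[p.~178]{Serre} asked whether one can save a full power of $B$. Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV} have confirmed this for covers of degree at least $4$, and a survey can be found in \cite{BPW}. Serre's exponent is the dimension of the covering variety $Y$, as in the dimension growth theorem. On a quadric, saving a full power of $B$ means reaching the exponent $\dim Y-1$. Our second result achieves this for all covers, whatever their degree or singularities, provided that $n$ is large.

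\begin{theorem}\label{t:thin}
There is an absolute constant $n_0$ with the following property. If $n\geq n_0$ and $\Upsilon\subset X(\QQ)$ is thin, then for any $\ve>0$ we have
$$
\cN(\Upsilon,B)\ll_{X,\Upsilon,\ve}B^{n-2+\ve}.
$$
\end{theorem}

The exponent is optimal whenever $X(\QQ)\neq\emptyset$, since a smooth hyperplane section through a rational point has $\gg B^{n-2}$ points of height at most $B$.

\begin{example}
Consider the integer polynomials $a_nt^n+\dots+a_0$ with $|a_i|\leq B$ and $2a_n^2=a_{n-1}^2+\dots+a_0^2$. By \cite[Example 1.9]{BL}, those whose Galois group is not $S_n$ come from a thin set. They include the ones with $a_0=0$. For $n\geq n_0$ their number is therefore $B^{n-2+o(1)}$.
\end{example}

We expect Theorem \ref{t:thin} to hold for all $n\geq 4$, but we do not prove this. Our constant $n_0$ is effective, but very large. The proof also uses the algebraic nature of thin sets, and does not apply to arbitrary sets $\Omega_p$.

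\subsection{Methods and earlier ideas}

For Theorem \ref{t:sieve} we use Heath-Brown's form of the circle method \cite{HB}, as in \cite{BL}, and we lower its conductor in the manner of \cite{Sardari} and \cite{HSS}. The dual sum is then treated as a bilinear form in the two sieving moduli, by means of a restriction estimate for the cone $F=0$.

For Theorem \ref{t:thin} we sieve with products of many small primes, of total size $B$. We show that each sieving function is of one of four types. It has a sparse Fourier transform (in one of two ways), or it is built from a single quadratic form, or it is uniform in a strong sense. This classification uses Xu's principle \cite{Xu} that moment bounds give stratifications. It also uses an inverse theorem whose outline follows Gowers \cite{Gowers} and Green and Tao \cite{GT}, with a tangent space argument in place of Freiman's theorem. For trace functions of one variable, inverse theorems go back to Fouvry, Kowalski and Michel \cite{FKM}.

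Our treatment of the uniform type is a variant of the $q$-analogue of van der Corput's method, which Heath-Brown and Pierce \cite{HBP} applied to smooth cyclic covers. For functions of few linear forms we use homogeneity to separate the moduli, as in work of Munshi \cite{Munshi}, together with a recursion modelled on those of Heath-Brown \cite{HB95} and Young \cite{Young}.

\subsection*{Layout of the paper}
Theorem \ref{t:sieve} is proved in \S\ref{s:sieve}. The classification of sieving functions occupies \S\ref{s:trace}, and Theorem \ref{t:thin} is proved in \S\ref{s:thin}.

\subsection*{Notation}
We put $N=n+1$, $e(t)=e^{2\pi it}$ and $e_L(t)=e(t/L)$. For a real vector $x$ we write $|x|$ for its supremum norm and $\|x\|$ for its distance to the nearest integer vector. The symbol $\E$ denotes an average over a finite set, or over a period. Norms of functions and operators refer to the corresponding probability measures. For a function $g$ on $(\ZZ/L\ZZ)^N$ we put $\widehat g(c)=\E_x g(x)e_L(-c\cdot x)$, and we call $g$ \emph{homogeneous} if $g(tx)=g(x)$ for all units $t$. A \emph{cone} is a set that is stable under non-zero scalars. Finally, $\nu_L(x)=L$ if $L\mid F(x)$, and $\nu_L(x)=0$ otherwise. All implied constants may depend on $F$.

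\section{The Selberg sieve at the optimal level}\label{s:sieve}

\subsection{A restriction estimate}

Let $\M$ be a real symmetric $N\times N$ matrix and let $R\geq 1$. Consider the operator with kernel $e(h'\cdot \M h)$, where $h,h'\in\ZZ^N$ range over $|h|\leq R_1$ and $|h'|\leq R_2$, with $R_1,R_2\asymp R$. Let $\Lambda(\M)$ be its norm, and put
$$
\cB(\M,R)=\{h\in\ZZ^N:|h|\leq R,\ \|\M h\|\leq 1/R\}.
$$
Cauchy's inequality and the usual pigeonhole argument (see the proof of \cite[Lemma 13.2]{Dav}) give
\begin{equation}\label{eq:weyl}
\Lambda(\M)^2\ll R^{-2N}\sum_{|h|\ll R}\prod_{i=1}^N\min\bigl(R,\|(\M h)_i\|^{-1}\bigr)
\ll (\log 2R)^N\,\frac{\#\cB(\M,R)}{R^N}.
\end{equation}

\begin{lemma}\label{l:restrict}
Let $g$ be a homogeneous function on $(\ZZ/L\ZZ)^N$ that is supported on the zeros of $F$. If $1\leq C<L/2$, then
$$
\sum_{0<|c|\leq C}|\widehat g(c)|^2\ll_\ve L^\ve (C/L)^2\|g\|_2^2.
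$$
\end{lemma}

\begin{proof}
Put $R=L/(10NC)$. By Parseval's identity we may assume that $R\geq 1$. Let $\Pi$ be the orthogonal projection onto the frequencies $0<|c|\leq C$. The unitary operators
$$
U_{b,t}\phi(x)=e_L(bF(x))\phi(tx),\qquad b\in\ZZ/L\ZZ,\quad t\in(\ZZ/L\ZZ)^*,
$$
form a group that fixes $g$. Their average is an orthogonal projection, and so
\begin{equation}\label{eq:group}
\|\Pi g\|_2^2\leq \|g\|_2^2\ \E_{b,t}\|\Pi U_{b,t}\Pi\|_\op.
\end{equation}

Let $\mathsf A$ be the operator that averages over the shifts $|h|\leq R$. Its Fourier multiplier is at least $1/2$ for $|c|\leq C$, whence $\|\Pi U_{b,t}\Pi\|_\op\leq 4\|\mathsf AU_{b,t}\mathsf A\|_\op$. A change of variables gives
$$
\langle U_{b,t}\mathsf A\phi_1,\mathsf A\phi_2\rangle
=\E_{x,h,h'}\,\phi_1(t(x-h))\overline{\phi_2(x-\bar th')}\,e_L\bigl(bF(x-h-\bar th')\bigr).
$$
Thus $\|\Pi U_{b,t}\Pi\|_\op\ll\Lambda(\alpha\M)$, where $\alpha=b\bar t/L$ and $\M$ is the Hessian of $F$. Choose a reduced fraction $a/r$ with $r\leq R$ and $|r\alpha-a|\leq 1/R$, and put $\tau=r+R^2|r\alpha-a|$. The first inequality in \eqref{eq:weyl}, with the standard estimate for sums of minima \cite[Chapter 2]{Vau}, yields
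$$
\Lambda(\alpha\M)\ll\Bigl(R^{-2}\sum_{|y|\ll R}\min(R,\|\alpha y\|^{-1})\Bigr)^{N/2}\ll L^\ve\tau^{-N/2}.
$$
Now let $\alpha$ run over the fractions with exact denominator $u\mid L$. If $\alpha=a/r$ then $\tau=u$. Among the other $\alpha$, there are $O(uT^2/R^2)$ with $\tau\leq T$, because $0<\|r\alpha\|\leq T/R^2$ for some $r\leq T$. Since $N\geq 5$, the sum of $\Lambda(\alpha\M)$ over these fractions is $O(L^\ve(u^{1-N/2}+u/R^2))$.

If $b/L$ has denominator $u$, then $U_{b,t}$ sends the frequency $c'$ to frequencies congruent to $tc'$ modulo $L/u$. Hence $\Pi U_{b,t}\Pi=0$ unless $y\equiv ty'\bmod{L/u}$ for some integers $|y|,|y'|\leq C$ with $y'\neq 0$. Each $y'$ allows at most $3C$ classes $t$ modulo $L/u$, so this happens for a proportion $O(L^\ve C^2u/L)$ of all $t$. The average in \eqref{eq:group} is therefore
$$
\ll L^{2\ve-1}\sum_{u\mid L}\Bigl(\frac{C^2u^{2-N/2}}{L}+\frac{u}{R^2}\Bigr)\ll L^{3\ve}\frac{C^2}{L^2}.\qedhere
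$$
\end{proof}

\subsection{The sieve weights}

Let $\Delta$ be twice the determinant of the Hessian of $F$, and put $\kappa(q)=\prod_{p\mid q}\omega_p/(1-\omega_p)$. For $p\nmid\Delta$ define a homogeneous function $f_p$ modulo $p^m$ as follows. If $p\mid x$ or $p^m\nmid F(x)$, then $f_p(x)=0$. Otherwise $f_p(x)=\kappa(p)$ if $x$ represents a point of $\Omega_{p^m}$, and $f_p(x)=-1$ if it does not. By Hensel's lemma, for all $j\geq m$ we have
\begin{equation}\label{eq:mean}
\E\,\nu_{p^j}f_p=0,\qquad \E\,\nu_{p^j}f_p^2=\sigma_p\kappa(p),
\end{equation}
where $\sigma_p=(p-1)p^{1-N}\#X(\FF_p)=1+O(p^{-3/2})$. Put $f_q=\prod_{p\mid q}f_p$.

Fix a small $\delta>0$, and assume that $B$ is large. In this section $U\lesssim V$ means $U\ll_{m,\delta} B^{O_{m,n}(\delta)}V$. Omitting the primes that divide $\Delta$ changes $G$ by a bounded factor. Hence there is a number $\xi\in[1,B^\theta]$, and a set $\mathcal Q\subset[\xi B^{-\delta},\xi]$ of square-free integers coprime to $\Delta$, such that
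$$
G_0=\sum_{q\in\mathcal Q}\kappa(q)\gg_{m,\delta} G(B^\theta).
$$
Let $w\geq 0$ be smooth and compactly supported in $\RR^N\setminus\{0\}$, with $w(x)\geq 1$ for $1/2\leq|x|\leq 1$. Each point counted by $\cN(\Omega,B)$ has a representative $x$ with $B/2<|x|\leq B$ that is a primitive vector times a power of $2$. For this vector $f_q(x)=\kappa(q)$. Thus
\begin{equation}\label{eq:selberg}
G_0^2\,\cN(\Omega,B)\leq\sum_{F(x)=0}w(x/B)\Bigl(\sum_{q\in\mathcal Q}f_q(x)\Bigr)^2.
\end{equation}

\begin{proposition}\label{p:corr}
Let $q_1,q_2\in\mathcal Q$ and $M=\xi^m$. Put $\beta=\eta=1$ if $N\leq 6$, and put $\beta=1+1/m$ and $\eta=\gcd(q_1,q_2)/\xi$ if $N\geq 7$. Then
$$
\sum_{F(x)=0}w(x/B)f_{q_1}(x)f_{q_2}(x)\ll B^{N-2}\sqrt{\kappa(q_1)\kappa(q_2)}
\Bigl(\1_{q_1=q_2}+B^{O(\delta)}\eta\,(M^2/B)^\beta\Bigr).
$$
\end{proposition}

For fixed $q_1$, the sum of $\eta$ over $q_2$ is at most $\xi$ if $N\leq 6$, and is $\lesssim 1$ if $N\geq 7$. Since $\theta<\theta_{m,n}$, the proposition shows that the right hand side of \eqref{eq:selberg} is $O(B^{N-2}G_0)$ when $\delta$ is small enough. This gives the upper bound in Theorem \ref{t:sieve}.

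\subsection{The exponential sums}

Put $L=(q_1q_2)^m$ and $R=B/\sqrt L$. We impose $L\mid F(x)$, and detect $F(x)/L=0$ by \cite[Thm.~1]{HB} with parameter $R$. After Poisson summation, the sum in Proposition \ref{p:corr} becomes
\begin{equation}\label{eq:delta}
c_RB^{N-2}\sum_{r\ll R}\sum_{c\in\ZZ^N}\fS_r(c)\,I^*_{r/R}(c/\sqrt L),
\end{equation}
where $c_R\ll 1$ and
\begin{align*}
\fS_r(c)&=\E_{y\bmod rL}\ \nu_L(y)f_{q_1}(y)f_{q_2}(y)\sum_{a\in(\ZZ/r\ZZ)^*}e_{rL}(aF(y)+c\cdot y),\\
I^*_\varrho(v)&=\int_{\RR^N} w(x)h(\varrho,F(x))e(-v\cdot x/\varrho)\,\mathrm dx.
\end{align*}
Here $h$ is Heath-Brown's kernel. By \cite[Lemmas 14, 15, 18 and 22]{HB}, used as in \cite[\S 4]{BL}, for any $A,\ve>0$ we have
\begin{equation}\label{eq:I}
I^*_\varrho(v)\ll\min\bigl\{1,\ \varrho^{-1}|v|^{-A},\ (\varrho^{-2}|v|)^\ve(\varrho/|v|)^{N/2-1}\bigr\}.
\end{equation}

Write $r=r_0r_1$, with $\gcd(r_0,L)=1$ and $r_1\mid L^\infty$. The Chinese remainder theorem and homogeneity give
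$$
\fS_r(c)=r_0^{-N}S_{r_0}(c)\prod_{p\mid L}\fS^{(p)}(c).
$$
Here $\fS^{(p)}$ is formed like $\fS_r$ from the $p$-parts of $r$, $q_1$ and $q_2$, and $S_{r_0}(c)$ is the complete sum in \cite[Thm.~2]{HB}. By \cite[Lemmas 25 and 28]{HB} we have $S_{r_0}(c)\ll r_0^{N/2+1}$, and if $N$ is odd and $|c|,T\ll B$, then $\sum_{r_0\leq T}|S_{r_0}(c)|\lesssim T^{(N+3)/2}$. It follows in all cases that
\begin{equation}\label{eq:r0}
\sum_{r_0\ll R}r_0^{\beta-N}|S_{r_0}(c)|\lesssim 1\qquad(|c|\leq B).
\end{equation}

\begin{lemma}\label{l:local}
Let $p\mid L$ and $p^\ell\,\|\,r$. There is a homogeneous function $\gamma_p\geq 0$ modulo $p^m$, depending on $r$ only through $\ell$, such that $\sum_{c\bmod p^m}\gamma_p(c)\leq p^m\sigma_p\kappa(p)$ and
$$
|\fS^{(p)}(c)|\leq p^{\ell(1-N/2)}\times
\begin{cases}\gamma_p(c)^{1/2}&\text{if $p\nmid\gcd(q_1,q_2)$,}\\ \gamma_p(c)&\text{if $p\mid\gcd(q_1,q_2)$.}\end{cases}
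$$
If $p\nmid r\gcd(q_1,q_2)$, then $\gamma_p=|\widehat{\nu_{p^m}f_p}|^2$.
\end{lemma}

\begin{proof}
In the first case put $u_a=\nu_{p^m}f_p\,e_{p^{m+\ell}}(aF)$ for $a\in(\ZZ/p^\ell\ZZ)^*$, so that $\fS^{(p)}(c)=\sum_a\widehat u_a(-c)$. The substitution $y\mapsto y+p^mz$ shows that $|\widehat u_a(c)|$ is unchanged when $p^ma\nabla F(z)$ is added to $c$. Hence it has period $p^m$, and
$$
\sum_{c\bmod p^m}|\widehat u_a(c)|^2=p^{-\ell N}\|u_a\|_2^2=p^{m-\ell N}\sigma_p\kappa(p).
$$
We take $\gamma_p=p^{\ell(N-1)}\sum_a|\widehat u_a|^2$ and apply Cauchy's inequality. This function is homogeneous, since multiplying $c$ by a unit permutes the terms.

In the second case
$$
\fS^{(p)}(c)=p^m\sum_a\E_y\,f_p(y)^2e_{p^{2m+\ell}}(aF(y)+c\cdot y),
$$
where $a$ runs over the classes modulo $p^{m+\ell}$ that are coprime to $p^\ell$. Replace $y$ by $y+p^mz$ and average over $z$. The resulting Gauss sum has modulus $p^{-\ell N/2}$ if $p^m\mid a\nabla F(y)+c$, and vanishes otherwise. So we may take
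$$
\gamma_p(c)=p^{m-\ell}\sum_a\E_y\,f_p(y)^2\,\1_{p^m\mid a\nabla F(y)+c}.\qedhere
$$
\end{proof}

\begin{lemma}\label{l:csum}
For $1\leq C\leq MB^\delta$ we have
$$
\sum_{0<|c|\leq C}\ \prod_{p\mid L}|\fS^{(p)}(c)|\lesssim r_1^{(3-N)/2}\,C^\beta\eta\sqrt{\kappa(q_1)\kappa(q_2)}.
$$
\end{lemma}

\begin{proof}
Put $\gamma_q=\prod_{p\mid q}\gamma_p$ and $\Sigma_i=\sum_{0<|c|\leq C}\gamma_{q_i}(c)$. The sum in question is at most $r_1^{1-N/2}\sqrt{\Sigma_1\Sigma_2}$.

Let $T=MB^{2\delta}/C$. We have $\gamma_{q_i}(tc)=\gamma_{q_i}(c)$ for each prime $t\in(T,2T]$ not dividing $q_i$. Since $T\geq B^\delta$, any vector arises as $tc$ in $O(1)$ ways. Therefore
\begin{equation}\label{eq:first}
\Sigma_i\lesssim T^{-1}\sum_{|c|\leq 2MB^{2\delta}}\gamma_{q_i}(c)\lesssim C\kappa(q_i).
\end{equation}
This suffices if $N\leq 6$.

For $N\geq 7$ write $q_i=a_is_i$, where $s_i$ collects the primes that divide $r\gcd(q_1,q_2)$. The function $\gamma_{s_i}$ is constant on orbits under the units, and so $\gamma_{s_i}(c)\lesssim\gcd(c,s_i^m)\kappa(s_i)$. If $C<a_i^m/2$, then Lemma \ref{l:restrict} gives
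$$
\Sigma_i\lesssim\kappa(s_i)\sum_{v\mid s_i^m}v\sum_{0<|c|\leq C/v}\gamma_{a_i}(c)\lesssim C^2a_i^{-m}\kappa(q_i).
$$
Combining this with \eqref{eq:first}, for every $C$ we obtain
$$
\Sigma_i\lesssim C\min(1,C/a_i^m)\kappa(q_i)\leq C^{1+1/m}a_i^{-1}\kappa(q_i).
$$
It remains to note that $s_1s_2\leq r_1\gcd(q_1,q_2)^2$.
\end{proof}

\subsection{Proof of Proposition \ref{p:corr}}

Consider first the terms with $c=0$ in \eqref{eq:delta}. If $p\mid r_1$ and $p^v\,\|\,L$, then $F(y)/p^v$ is equidistributed modulo $p^\ell$ as $y$ runs over the lifts of a primitive zero modulo $p^v$. Thus $\fS^{(p)}(0)=0$. For $r_1=1$ we use \eqref{eq:mean}. We find that the terms with $c=0$ vanish unless $q_1=q_2$, when they contribute $O(B^{N-2}\kappa(q_1))$.

The terms with $|c|>MB^\delta$ are negligible, by \eqref{eq:I} and the trivial bound $\fS_r(c)\ll rL\sqrt{\kappa(q_1)\kappa(q_2)}$. We split the others into ranges $C/2<|c|\leq C$. As $\beta\leq (N-3)/2$, the estimate \eqref{eq:I} gives
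$$
I^*_{r/R}(c/\sqrt L)\lesssim\Bigl(\frac{r_0r_1M^2}{BC}\Bigr)^\beta.
$$
We sum over $r_0$ by \eqref{eq:r0}, and then over $c$ by Lemma \ref{l:csum}. Each pair $(r_1,C)$ contributes
$$
\lesssim B^{N-2}r_1^{\beta+(3-N)/2}\,\eta\,(M^2/B)^\beta\sqrt{\kappa(q_1)\kappa(q_2)}.
$$
The exponent of $r_1$ is at most $0$, and the number of pairs is $\lesssim 1$. \qed

\subsection{Optimality of the level}

Let $n\in\{4,5\}$. Take a quadric $X$ that contains a rational linear space $W$ of dimension $n-3$, and put $\Omega_{p^m}=W(\ZZ/p^m\ZZ)$. Then $\cN(\Omega,B)\gg B^{n-2}$, while the primes alone give $G(\xi)\gg\xi^{2m+1}/\log\xi$. So the bound fails for $\theta>1/(2m+1)$.

Let $n\geq 6$ and take $F=x_0x_1-F_0(x_2,\dots,x_n)$, with $F_0$ non-singular and isotropic. It suffices to treat $1/(2m)<\theta<1/m$. Choose a prime $p$ with $B^\theta/4\leq p\leq B^\theta/2$ and put $M=p^m$. Let $\Omega_{p^m}=\{(1:0:\dots:0)\}$, and impose no condition at other primes. Then $B^{n-1}/G(B^\theta)\ll(B/M)^{n-1}$. On the other hand, the points $(x_0:0:Mz)$, with $p\nmid x_0$ and $z$ a primitive zero of $F_0$, show that $\cN(\Omega,B)\gg B(B/M)^{n-3}$. The ratio $M^2/B$ is unbounded. This completes the proof of Theorem \ref{t:sieve}. \qed

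\section{Trace functions on quadrics}\label{s:trace}

\subsection{Stratification}

Let $K$ be a number field and let $\fo=\mathcal O_K[1/D]$, where $D$ is divisible by $\Delta$ and by a fixed prime $\ell$. We shall enlarge $K$ and $D$ finitely often without comment. In this section $\FF$ runs over the finite fields equipped with a map $\fo\to\FF$, and $q=\#\FF$. Implied constants are independent of $\FF$.

Fix an isomorphism $\overline{\QQ}_\ell\cong\CC$, and let $V$ be a separated $\fo$-scheme of finite type. A \emph{trace function} on $V$ is a family of functions $V(\FF)\to\CC$ that is an integral linear combination of Frobenius traces of mixed constructible $\overline{\QQ}_\ell$-sheaves. This class is closed under sums, products, complex conjugation, pull-back and multiplication by $q^{\pm 1}$. By the trace formula and Deligne's theorem \cite[Thm.~3.3.1]{Deligne}, it is also closed under summation over the fibres of a morphism. The first two parts of the next lemma are a form of Xu's principle \cite[\S 3]{Xu}.

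\begin{lemma}\label{l:strat}
Let $\varphi$ be a trace function on $V$. There is a finite partition of $V$ into locally closed subschemes $V_i$, smooth over $\fo$ with geometrically irreducible fibres of dimension $d_i$, and there are $w_i\in\ZZ\cup\{-\infty\}$, with the following properties.
\begin{enumerate}
\item We have $\varphi\ll q^{w_i/2}$ on $V_i(\FF)$.
\item We have $\sum_{V_i(\FF)}|\varphi|^2\gg q^{w_i+d_i}$ for a sequence of fields whose characteristic tends to infinity.
\item If $0\leq\varphi\leq 1+O(q^{-1/2})$, then $\varphi=\epsilon_i+O(q^{-1/2})$ on $V_i(\FF)$, with $\epsilon_i\in\{0,1\}$.
\end{enumerate}
If $V=T\times\AA^N$ and $\sum_c|\varphi(t,c)|^2\ll q^b$ uniformly in $t\in T(\FF)$, then one can also arrange that the fibres of $V_i\to T$ have dimension at most $b-w_i$.
\end{lemma}

\begin{proof}
Choose the strata so that $\varphi$ is a combination of traces of pure lisse sheaves on each of them. Let $w_i$ be the largest weight whose contribution is non-zero at points of $V_i$ of arbitrarily large characteristic. Then (1) holds after $D$ is enlarged.

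Take such a point, over a field $\FF_0$. On the fibre over $\FF_0$, write the part of weight $w_i$ as a combination of distinct irreducible sheaves, with multiplicities $m_j\in\ZZ$. These are not all zero. By Deligne's theorem and Schur's lemma, the quantity $q^{-w_i-d_i}\sum_{V_i(\FF)}|\varphi|^2$ has Ces\`aro mean $\sum m_j^2\geq 1$ as $\FF$ runs over the extensions of $\FF_0$. This proves (2).

In case (3) we have $w_i\leq 0$, by (2). Fix a point of $V_i(\FF)$. Over the extension of degree $k$, the part of weight $0$ takes a value $a(k)=\sum_\omega m_\omega\omega^k$ at this point, where $m_\omega\in\ZZ$ and the $\omega$ are distinct and of modulus $1$. Since $a(k)$ is within $o(1)$ of $[0,1]$, the mean of $|a(k)|^2$ is at most the mean of $a(k)$. This says that $\sum m_\omega^2\leq m_1$. Hence $a(k)=m_1\in\{0,1\}$, and this number is the virtual rank, which is constant on $V_i$.

For the last claim, use generic flatness and noetherian induction to choose the strata so that each $V_i$ maps into a subvariety $T_i\subset T$, with non-empty fibres of dimension $d_i-\dim T_i$. Then apply (2).
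\end{proof}

\subsection{An inverse theorem}

Let $\psi$ be a non-trivial additive character of $\FF$, equal to $e_p$ when $\FF=\FF_p$. For $g:\FF^N\to\CC$ and $z=(h,c)\in\FF^{2N}$, put
$$
A_g(z)=\E_x\,g(x+h)\overline{g(x)}\psi(-c\cdot x).
$$
Then $|A_g|\leq\|g\|_2^2$ and $\sum_z|A_g(z)|^2=q^N\|g\|_2^4$.

\begin{lemma}\label{l:inverse}
There is an absolute constant $C_1\in\mathbb N$ with the following property. Let $S\subset\AA^{2N}$ be a fixed locally closed subscheme, smooth over $\fo$ of relative dimension at most $N+10$. Let $g:\FF_p^N\to\CC$ satisfy $g\ll p$, and suppose that $|A_g|\geq p^{-6/5}$ on a set $E\subset S(\FF_p)$ with $\#E\gg p^{N-200}$. If $p$ is large, then there are a quadratic form $Q$ over $\FF_p$ and a vector $c_0$ such that $(h,\nabla Q(h)+c_0)\in E$ for at least $p^{N-C_1}$ values of $h$.
\end{lemma}

\begin{proof}
We write $C$ for absolute constants, which may change from line to line. Factors that depend on $N$ or $S$ are absorbed by a power of $p$.

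Let $U(z)\phi(x)=\phi(x+h)e_p(-c\cdot x)$, so that $A_g(z)=\langle U(z)g,g\rangle$. The product $U(z)U(z')$ is a unimodular multiple of $U(z+z')$, and $\tr U(z)=p^N\1_{z=0}$. For suitable unimodular $a_z$, the operator $\mathsf T=p^{-N}\sum_{z\in E}a_zU(z)$ has $\langle \mathsf Tg,g\rangle\geq p^{-C}$. Let $r(y)$ be the number of pairs $(z,z')\in E^2$ with $z-z'=y$. Then
$$
p^{-C}\leq\|\mathsf T\|_\op^4\leq\tr\bigl((\mathsf T^*\mathsf T)^2\bigr)\leq p^{-3N}\sum_yr(y)^2.
$$
Since $\#E\leq p^{N+C}$, there are at least $p^{2N-C}$ pairs $(z,z')\in E^2$ with $r(z-z')\geq p^{N-C}$.

The tangent space of $S\cap(S+y)$ at $z$ is $T_zS\cap T_{z-y}S$. The points at which this has dimension at most $d$ lie on components of dimension at most $d$, so there are $O(p^d)$ of them. Hence $\dim(T_zS\cap T_{z'}S)\geq N-C$ for at least $p^{2N-C}$ pairs. We may therefore fix $V=T_{z'}S$ so that the projection $S\to\AA^{2N}/V$ has a differential of rank at most $C$ at $p^{N-C}$ points of $E$.

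In characteristic $0$, the locus where the differential has rank at most $C$ has an image of dimension at most $C$, by \cite[Prop.~III.10.6]{Har}. This is true for every $V$, and it is a first order statement about the fixed scheme $S$. So it is true for every $V$ in large characteristic. The image belongs to a bounded family, and thus has $O(p^C)$ points. It follows that some coset of $V$ contains $p^{N-C}$ points of $E$.

Give $\FF_p^{2N}$ the symplectic form $c\cdot h'-c'\cdot h$. Write $V=V_0\oplus V_1$, where $V_0$ is the radical and $\dim V_1=2u$. By the Stone--von Neumann theorem, the operators $U(z)$ with $z\in V_1$ act as $p^{N-u}$ copies of one irreducible representation. Any combination $\mathsf T_1=\sum_{z\in V_1}a_zU(z)$ therefore satisfies
$$
\|\mathsf T_1\|_\op^2\leq p^{u-N}\tr(\mathsf T_1^*\mathsf T_1)=p^u\sum|a_z|^2.
$$
By duality, the sum of $|A_g|^2$ over any coset of $V_1$ is at most $p^u\|g\|_2^4$. Counting the points of $E$ in our coset of $V$, we obtain $p^{N-C}\leq p^{N+10-2u}p^{u+C}$. Thus $u\leq C$, and some coset of $V_0$ contains $p^{N-C}$ points of $E$.

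Finally, $\sum_c|A_g(h,c)|^2\ll p^4$, so $E$ has at most $p^7$ points above each $h$. Hence the projection $(h,c)\mapsto h$ has a kernel of dimension at most $C$ on $V_0$. A complement to this kernel is the graph of a linear map on a subspace of $\FF_p^N$. Since it is isotropic, the map extends to a symmetric one, $h\mapsto\nabla Q(h)$. Some coset of the graph contains $p^{N-C}$ points of $E$, as required.
\end{proof}

\subsection{The four types}

We now fix the absolute constants
$$
C_2=2C_1+19,\qquad C_3=C_2+170,\qquad \rho=12C_3+1,\qquad C_4=C_1+\rho+4,
$$
and put $n_0=20C_4$. For the rest of the paper $n\geq n_0$. On $\FF^N$ put $\nu=q\1_{F=0}$ and $\|f\|_\nu^2=\E\,\nu|f|^2$. Let $\mathcal U$ be the open scheme of quadratic forms $Q$ such that $aF+uQ$ has rank at least $\rho$ for all $(a,u)\neq(0,0)$ over the algebraic closure.

\begin{proposition}\label{p:types}
Let $f$ be a homogeneous trace function on $\AA^N$ with
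$$
f\ll 1,\qquad \E\,\nu f\ll q^{-1/2},\qquad \|f\|_\nu^2=1+O(q^{-1/2}).
$$
There is a homogeneous trace function $f'$, equal to $f+O(q^{-1/2})$ on the cone over a dense open subset of $X$, such that one of the following holds for all large prime fields $\FF=\FF_p$.
\begin{itemize}
\item[(A)] We have $f'=\phi_p\circ\varpi$, where $\varpi:\ZZ^N\to\ZZ^j$ is a fixed linear surjection with $1\leq j\leq C_4+1$, and $\phi_p\ll 1$ is homogeneous with mean $0$ on $\FF_p^j$.
\item[(B)] We have $\widehat{f'}\ll p^{-j/2}\1_{Z(\FF_p)}$. Here $Z$ is a fixed geometrically irreducible closed cone of dimension $j$, with $1\leq j\leq C_4+1$, that is not a linear space defined over $\QQ$.
\item[(C)] We have $f'=\sum_{u\in\FF_p^*}e_p(uQ)\phi_{p,u}$, where $Q\in\mathcal U(\FF_p)$, and each $\phi_{p,u}$ has $\|\phi_{p,u}\|_2^2\ll 1/p$ and $O(p^{C_2})$ non-zero Fourier coefficients.
\item[(D)] We have $f'\ll 1$, and $|A_{\nu f'}(z)|<p^{-6/5}$ for all but at most $p^{N-200}$ points $z$.
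\end{itemize}
\end{proposition}

\begin{proof}
It suffices to find $f'$ with $\|f-f'\|_\nu\to 0$. Indeed, Lemma \ref{l:strat} then shows that $f-f'$ has negative weight on the open stratum of an affine chart of $X$.

For a function $\phi$, and a set $\cS$ of polynomials without constant term, put
$$
\lambda_\phi(\Theta)=\E\,\nu\phi\,\psi(-\Theta),\qquad
\phi_\cS=\sum_{\Theta\in\cS}\lambda_\phi(\Theta)\psi(\Theta),\qquad
\mu_\phi(\cS)=\sum_{\Theta\in\cS}|\lambda_\phi(\Theta)|^2.
$$
We identify a vector $c$ with the form $c\cdot x$. Our sets $\cS$ will consist either of $O(q^{N/2-2})$ linear forms, or of $O(q^{\rho/2-2})$ polynomials $uQ+c$ with one $Q\in\mathcal U(\FF)$. Since $\nu=\sum_a\psi(aF)$, Gauss sums show that the Gram matrix of the functions $\psi(\Theta)$, with respect to $\nu$, is within $O(1/q)$ of the identity in operator norm. Hence
\begin{equation}\label{eq:bessel}
\|\phi_\cS\|_\nu^2=(1+O(q^{-1}))\mu_\phi(\cS),\qquad
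\|\phi-\phi_\cS\|_\nu^2=\|\phi\|_\nu^2-(1+O(q^{-1}))\mu_\phi(\cS).
\end{equation}
In particular, $0\leq\mu_f(\cS)\leq 1+O(q^{-1/2})$.

If $\cS$ is a constructible cone, or varies in a constructible family of cones, then $f_\cS$ and $\mu_f(\cS)$ are trace functions. To see this, sum over each punctured line and use $\sum_{u\neq 0}\psi(ut)=q\1_{t=0}-1$. The same identity shows that $\lambda_f(c)$ defines a trace function on $\PP^{N-1}$. Note also that if $W$ is a linear space of dimension at most $C_4+1$, then
\begin{equation}\label{eq:bounded}
f_W(x)=\E_{y\in W^\perp}(\nu f)(x+y)\ll 1,
\end{equation}
because $F$ does not vanish identically on $W^\perp$.

\smallskip
\emph{Step 1: linear phases.} Apply Lemma \ref{l:strat} to $\lambda_f$ on $\PP^{N-1}$. Let $Z_i\subset\AA^N\setminus\{0\}$ be the cones over the strata, with dimensions $j_i$ and weights $w_i$. Parseval's identity gives $w_i+j_i\leq 1$. If $j_i\leq C_4+1$, then \eqref{eq:bessel} gives $w_i+j_i\leq 0$.

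Suppose that $w_i+j_i=0$ for some $i$ with $j_i\leq C_4+1$. Then $\mu_f(Z_i)$ does not tend to $0$, and so it is $1+O(q^{-1/2})$ by Lemma \ref{l:strat}(3). If the closure of $Z_i$ is a linear space $W$ defined over $\QQ$, then $f'=f_{W\setminus\{0\}}$ has type (A), by \eqref{eq:bounded}. Otherwise $f'=f_{Z_i}$ has type (B). We may thus assume that
\begin{equation}\label{eq:nolin}
w_i+j_i\leq -1\quad\text{whenever }j_i\leq C_4+1.
\end{equation}

\smallskip
\emph{Step 2: quadratic phases.} On $\mathcal U\times\AA^N$ consider the trace function
$$
\Phi(Q,c)=\sum_{u\neq 0}|\lambda_f(uQ+uc)|^2.
$$
We have $\sum_c\Phi\ll q^2$, and so $\sum_c\Phi^2\ll q^4$. Take the strata of weight at least $-2C_1-14$, and form the cone that they generate in each fibre. By Lemma \ref{l:strat}, this gives a constructible family of cones $\mathcal Z_Q$ of dimension at most $C_2$, such that
\begin{equation}\label{eq:ZQ}
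|\lambda_f(Q+c)|^2\ll q^{-C_1-7}\qquad(c\notin\mathcal Z_Q).
\end{equation}
Put $\cS_Q=\{uQ+c:u\neq 0,\ c\in\mathcal Z_Q\}$, and apply Lemma \ref{l:strat}(3) to the trace function $\mu_f(\cS_Q)$ on $\mathcal U$.

Suppose that it is $1+O(q^{-1/2})$ on some stratum. After enlarging $K$ and $D$, we choose an $\fo$-point $Q$ of that stratum and take $f'=f_{\cS_Q}$. This function is homogeneous. We have $\lambda_f(t^2uQ+tc)=\lambda_f(uQ+c)$, so the contribution of $u$ to $\mu_f(\cS_Q)$ depends only on the square class of $u$. It is therefore $O(1/q)$, and $f'$ has type (C). We may thus assume that
\begin{equation}\label{eq:noquad}
\mu_f(\cS_Q)\ll q^{-1/2}\quad\text{for all }Q\in\mathcal U(\FF).
\end{equation}

\smallskip
\emph{Step 3: the remaining case.} Let $\cL$ be the union of $\{0\}$ and of those linear spans $\langle Z_i\rangle$ that have dimension at most $C_4$. Then $\mu_f(\cL)\ll 1/q$. This follows from \eqref{eq:nolin} on the strata with $j_i\leq C_4+1$, and from $w_i\leq -C_4-1$ on the others. Put $f'=f-f_\cL$ and $g=\nu f'$. Then $\|f-f'\|_\nu^2\ll 1/q$, and $f'\ll 1$ by \eqref{eq:bounded} and inclusion--exclusion. Moreover
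\begin{equation}\label{eq:ghat}
\widehat g(c)=\1_{c\notin\cL}\,\lambda_f(c)+O(q^{C_4+1-N/2}).
\end{equation}

Suppose that (D) fails for a large prime $p$. The sum $\Psi(h,c)=\sum_{t\neq 0}|A_g(h,tc)|^2$ is a trace function. Since $\|g\|_2^2\ll q$, we have $\Psi\ll q^3$ and $\sum\Psi\ll q^{N+3}$, so that $\sum\Psi^2\ll q^{N+6}$. The points with $|A_g|\geq p^{-6/5}$ lie in strata of weight at least $-4$, and these have dimension at most $N+10$. Lemma \ref{l:inverse} now supplies $Q$, $c_0$ and a set $\cH$ with $\#\cH\geq p^{N-C_1}$, such that $|A_g(h,\nabla Q(h)+c_0)|\geq p^{-6/5}$ for $h\in\cH$. In terms of the Fourier coefficients of $g\,e_p(-Q)$, this reads
\begin{equation}\label{eq:large}
\Bigl|\sum_cb(c)e_p(c\cdot h)\Bigr|\geq p^{-6/5}\quad(h\in\cH),\qquad
b(c)=\lambda_{f'}(Q+c)\overline{\lambda_{f'}(Q+c-c_0)}.
\end{equation}
Call a set of frequencies \emph{negligible} if $\sum|b(c)|^2\ll p^{-N-3}\#\cH$ over that set. By Parseval's identity, such a set contributes $o(p^{-6/5})$ to \eqref{eq:large} for most $h\in\cH$.

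Assume first that $Q\in\mathcal U(\FF_p)$. Let $\Xi$ be the set of $c$ with $|\lambda_{f'}(Q+c)|^2\geq p^{-C_1-4}$, so that $\#\Xi\ll p^{C_1+5}$. The frequencies with $c\notin\Xi$ or $c-c_0\notin\Xi$ are negligible. By Cauchy's inequality, $\mu_{f'}(Q+\Xi)\gg p^{-6/5}$. Homogeneity then gives $\mu_{f'}(\cS)\gg p^{-1/5}$ for
$$
\cS=\{t^2Q+tc:t\neq 0,\ c\in\Xi\}.
$$
We have $\mu_{f-f'}(\cS)\ll 1/p$ by \eqref{eq:bessel}, and $\mu_f(\cS\setminus\cS_Q)\ll 1/p$ by \eqref{eq:ZQ}. Hence $\mu_f(\cS_Q)\gg p^{-1/5}$, contrary to \eqref{eq:noquad}.

Assume next that $Q\notin\mathcal U(\FF_p)$. Then $Q=aF+Q'$, where $Q'$ has rank less than $\rho$. The scalar $a$ is unique, and so lies in $\FF_p$. As $g$ is supported on $F=0$, adding $a\nabla F(h)$ to $c$ does not change $|A_g(h,c)|$. On fixing the value of $\nabla Q'(h)$, we obtain \eqref{eq:large} with $Q=0$, a new $c_0$, and $\#\cH\geq p^{N-C_1-\rho}$.

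By \eqref{eq:ghat}, the frequencies for which $c$ or $c-c_0$ lies in $\cL$, or in a stratum with $j_i>C_4$, are negligible. We split the others according to the strata $Z_i\ni c$ and $Z_{i'}\ni c-c_0$. One of the resulting sets, $\Xi$ say, contributes $\gg p^{-6/5}$ for $\gg\#\cH$ values of $h$. By \eqref{eq:nolin},
$$
\sum_{c\in\Xi}|b(c)|^2\ll p^{-1-j_i}\cdot p^{-1}.
$$
Since $Z_i\not\subset\cL$, we have $\dim\langle Z_i\rangle>C_4$. So we can choose $p$ of these values of $h$ that are distinct modulo $\langle Z_i\rangle^\perp$. If $h\notin\langle Z_i\rangle^\perp$, then $c\cdot h=0$ cuts out a proper subvariety of the irreducible cone $Z_i$, and summing along lines gives
$$
\sum_{c\in Z_i(\FF_p)}e_p(c\cdot h)\ll p^{j_i-1}.
$$
The Gram matrix of our $p$ characters on $Z_i(\FF_p)$ thus has norm $O(p^{j_i})$. It follows that $p\cdot p^{-12/5}\ll p^{j_i}\cdot p^{-2-j_i}$, which is false for large $p$. Hence $f'$ has type (D).
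\end{proof}

\section{Thin sets on quadrics}\label{s:thin}

Fix $k\geq 1$ and let $P$ be large. Put $B=c_FP^k$, where $c_F\leq 1/2$ is a positive constant chosen so that $|F(x)|<P^{2k}$ for $|x|\leq 2B$. In this section $w\geq 0$ is smooth, supported in $|x|\leq 2$, and at least $1$ on $|x|\leq 1$. Implied constants may depend on $k$. We now write $U\lesssim V$ for $U\ll P^{C}V$, where the exponent $C$ depends only on $N$, and \emph{not} on $k$.

For each prime $p$ that splits completely in $K$, fix a map $\fo\to\FF_p$. Let $\cP_1,\dots,\cP_k$ be disjoint sets of such primes in $(P,2P]$, each of cardinality $\gg P/\log P$.

\begin{proposition}\label{p:moment}
Let $f'$ be of one of the types \textup{(A)--(D)}, and let $f_p$ be the corresponding function on $\FF_p^N$. Then
$$
\sum_{F(x)=0}w(x/B)\prod_{i=1}^k\bigl|\E_{p\in\cP_i}f_p(x)\bigr|^2\lesssim B^{N-3}.
$$
\end{proposition}

\subsection{Proof of Theorem \ref{t:thin}}

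Salberger's dimension growth theorem \cite{Sal} states that an integral projective variety $V$ over $\QQ$ of degree at least $2$ has $O_{V,\ve}(C^{\dim V+\ve})$ rational points of height at most $C$. Let $Z\subset\AA^N$ be a geometrically irreducible closed cone of dimension $j\geq 1$ over a number field, which is not a linear space defined over $\QQ$. Then
\begin{equation}\label{eq:growth}
\#\{c\in Z\cap\ZZ^N:|c|\leq C\}\ll C^{j-1+\ve}.
\end{equation}
If $Z$ is defined over $\QQ$, this follows from Salberger's theorem. If not, its rational points lie on its intersection with a conjugate, and the trivial bound suffices. Since $X$ contains no linear divisor, a proper closed subset of $X$ has $O(B^{n-2+\ve})$ points of height at most $B$.

It remains to treat $\Upsilon=\pi(Y(\QQ))$. Choose a dense open set $U\subset X$ over which $\pi$ is finite and \'etale. Over a suitable $K$, the cover is the quotient of a geometrically connected Galois cover of $U$, with group $\Gamma$, by a proper subgroup. The union $\Gamma_1$ of the conjugates of this subgroup is not all of $\Gamma$. Write
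$$
\1_{\Gamma_1}-\frac{\#\Gamma_1}{\#\Gamma}=\sum_{\chi\neq 1}a_\chi\chi
$$
in terms of irreducible characters. After spreading out over $\fo$, put $f_\chi(x)=\chi(\mathrm{Frob}_x)$ if $x$ represents a point of $U(\FF)$, and $f_\chi(x)=0$ otherwise. By the Chebotarev density theorem over finite fields, $f_\chi$ satisfies the hypotheses of Proposition \ref{p:types} when $\chi\neq 1$. Let $f'_\chi$ be the resulting function.

If a point of $\Upsilon$ reduces into $U$, then its Frobenius class lies in $\Gamma_1$. Hence there is an integral form $F_1$, not vanishing identically on $X$, such that
\begin{equation}\label{eq:bias}
\sum_{\chi\neq 1}a_\chi f'_{\chi,p}(x)=1-\frac{\#\Gamma_1}{\#\Gamma}+O(p^{-1/2})
\end{equation}
whenever the primitive vector $x$ represents a point of $\Upsilon$ and $p\nmid F_1(x)$ is a large split prime. We may discard the points with $F_1(x)=0$. For any other point of height at most $B$, at most $k_0=O(1)$ primes in $(P,2P]$ divide $F_1(x)$.

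Divide the split primes in $(P,2P]$ into $k_0+k\#\Gamma$ sets of nearly equal size. For each set $\cP$ that contains no divisor of $F_1(x)$, it follows from \eqref{eq:bias} that $|\E_{p\in\cP}f'_{\chi,p}(x)|\gg 1$ for some $\chi$. The same $\chi$ must occur for $k$ of the sets. Summing Proposition \ref{p:moment} over the $O(1)$ choices of $\chi$ and of these sets, we find that the number of remaining points is
$$
\lesssim B^{N-3},\quad\text{that is,}\quad \ll B^{n-2+O_N(1/k)}.
$$
The theorem follows on taking $k$ large. \qed

\medskip
We now prove Proposition \ref{p:moment}. Expanding the squares gives an average over primes $p_i,p_i'\in\cP_i$. Put
$$
J=\{i:p_i\neq p_i'\},\qquad l=\#J.
$$
A given set $J$ occurs with probability $O((\log P/P)^{k-l})$. Thus it is enough to show that
\begin{equation}\label{eq:goal}
\Sigma=B^{2-N}\sum_{F(x)=0}w(x/B)\prod_{i=1}^kf_{p_i}(x)\overline{f_{p_i'}(x)}\lesssim P^{-l},
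\end{equation}
on average over the primes with a given $J$. We take this route for all types except (A).

\subsection{Types (A) and (B)}

\begin{lemma}\label{l:kernel}
For $\zeta\in\RR^N$ put $\tau(\zeta)=\min_{r\in\mathbb N}\max(r,B\|r\zeta\|)$, which is at most $B$. Then
$$
B^{2-N}\sum_{F(x)=0}w(x/B)e(\zeta\cdot x)\ll\tau(\zeta)^{2-N/2}.
$$
\end{lemma}

\begin{proof}
Write $\alpha\in[0,1]$ as $a/r+\vartheta$, with $\gcd(a,r)=1$, $r\leq B$ and $|\vartheta|\leq 1/(rB)$. Put $T(\alpha)=r(1+B^2|\vartheta|)\leq 2B$. Apply Poisson summation modulo $r$. The normalised Gauss sums are $O(r^{-N/2})$. The integral at the frequency $c$ is
$$
\ll(1+B^2|\vartheta|)^{-N/2}\bigl(1+B|r\zeta-c|/T(\alpha)\bigr)^{-2N},
$$
by stationary phase. Therefore
$$
B^{-N}\sum_xw(x/B)e(\alpha F(x)+\zeta\cdot x)\ll\bigl(T(\alpha)+B\|r\zeta\|\bigr)^{-N/2}\leq\max(T(\alpha),\tau(\zeta))^{-N/2}.
$$
The set on which $T(\alpha)\leq T$ has measure $O(T^2/B^2)$, and we integrate over $\alpha$.
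\end{proof}

Type (A) will be reduced to the following estimate, in which there is no quadric.

\begin{lemma}\label{l:proj}
Let $\phi_p\ll 1$ be homogeneous functions of mean $0$ on $\FF_p^j$. For any fixed $C\geq 1$ we have
$$
P^{-jk}\sum_{|y|\leq CP^k}\ \prod_{i=1}^k\bigl|\E_{p\in\cP_i}\phi_p(y)\bigr|^2\ll P^{j}(\log P/P)^k.
$$
\end{lemma}

\begin{proof}
We use induction on $k$, for all $C$ at once. The case $k=0$ is trivial. Choose a Schwartz function $W\geq 0$, with $W(y)\geq 1$ for $|y|\leq C$, whose Fourier transform has compact support. Insert the weight $W(y/P^k)$ and expand the squares. Let $q\asymp P^{k+l}$ be the product of the distinct primes in a given term. By Poisson summation and homogeneity, this term is
$$
\sum_{|c|\ll P^l}\widehat W(-cP^k/q)\prod_{i\in J}\widehat\phi_{p_i}(c)\overline{\widehat\phi_{p_i'}(c)}\prod_{i\notin J}\widehat{|\phi_{p_i}|^2}(c).
$$
The last product is $O(1)$.

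We separate the primes in the weight by Mellin inversion in $q/P^{k+l}$, which lies in a fixed compact interval. We separate them in the condition $p\neq p'$ by writing $\1_{p\neq p'}$ as the expectation of $4\epsilon_p(1-\epsilon_{p'})$, for independent uniform $\epsilon_p\in\{0,1\}$. Both operations merely multiply the $\phi_p$ by bounded scalars, which preserves the hypotheses. By Cauchy's inequality, it now suffices to prove that
\begin{equation}\label{eq:dual}
\sum_{|c|\ll P^l}\ \prod_{i=1}^l\bigl|\E_{p\in\cP_i}\widehat\phi_p(c)\bigr|^2\ll P^j(\log P/P)^l\qquad(0\leq l\leq k).
\end{equation}

This is clear for $l=0$. Homogeneity gives
$$
\widehat\phi_p(c)=(p-1)^{-1}\,\E_y\,\phi_p(y)(p\1_{c\cdot y=0}-1),
$$
which is $O(1/p)$ for $c\neq 0$, while $\widehat\phi_p(0)=0$. So for $l\geq 1$ we may replace the factor with $i=l$ by $O(P^{-2})$. We then repeat the above procedure with the other $l-1$ factors. Note that $|\widehat\phi_p|^2$ is the Fourier transform of a bounded homogeneous function, namely a convolution.

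If $h\leq l-1$ of the pairs of primes are unequal, then the modulus is $\asymp P^{l-1+h}$. Such terms contribute at most a constant times the supremum, over the admissible data, of
$$
P^{-2}\Bigl(\frac{\log P}{P}\Bigr)^{l-1-h}\cdot P^{-j(h-1)}\sum_{|y|\ll P^{h-1}}\ \prod_{i=1}^h\bigl|\E_{p\in\cP_i}\phi_p(y)\bigr|^2.
$$
If $h=0$, the expression after the dot is $O(P^j)$. If $h\geq 1$, we bound one factor by $O(1)$, and the induction hypothesis shows that it is $O(P^j(\log P/P)^{h-1})$. Both cases agree with \eqref{eq:dual}.
\end{proof}

\subsubsection*{Type (A)}
We detect $\varpi(x)=y$ by an integral over $\vartheta\in(\RR/\ZZ)^j$, and apply Lemma \ref{l:kernel} with $\zeta=\varpi^T\vartheta$. Since $\varpi$ is surjective, $\|r\varpi^T\vartheta\|\gg\|r\vartheta\|$. So the set on which $\tau(\zeta)\leq T$ has measure $O(T^{j+1}B^{-j})$, and
$$
\sum_{F(x)=0,\ \varpi(x)=y}w(x/B)\ll B^{N-2-j},
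$$
uniformly in $y$. Proposition \ref{p:moment} now follows from Lemma \ref{l:proj}.

\subsubsection*{Type (B)}
Let $q\asymp P^{k+l}$ be the product of the distinct primes in \eqref{eq:goal}. Expand the product of functions there in the characters $e_q(c'\cdot x)$. The coefficients are $O(P^{-jl})$. They vanish unless $c'$ lies in a cone $Z_p$ modulo each $p\mid q$. Here $Z_p=Z(\FF_p)$ if $p$ occurs once, and $Z_p=Z(\FF_p)-Z(\FF_p)$ if it occurs twice. In both cases $\#Z_p\ll p^{2j}$.

If $\tau(c'/q)\leq T$, then $rc'\equiv c\bmod q$ for some $r\leq T$ and $|c|\ll TP^l$. The vector $c$ also lies in every $Z_p$, and each pair $(r,c)$ comes from $O(r^{2j})$ frequencies $c'$. Let $n(T)$ be the number of $|c|\ll TP^l$ that lie in every $Z_p$. Lemma \ref{l:kernel} gives
$$
\Sigma\ll P^{-jl}\sum_{T}T^{2j+3-N/2}\,n(T),
$$
where $T\leq 2B$ runs over powers of $2$. Since $N/2>6j+3$, it suffices to show that $n(T)\lesssim T^{4j}P^{(j-1)l}$ on average. Let $t\leq k$ be the least integer with $P^t\geq T$. Then $c$ is determined, up to $O(1)$ choices, by its residues modulo any $l+t$ of the primes.

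If $t\geq l$, this gives $n(T)\ll P^{4jt}\lesssim T^{4j}$. Suppose that $t<l$. By \eqref{eq:growth} with $\ve=1/k$, there are $\lesssim(TP^l)^{j-1}$ vectors $c$ on $Z$ itself. For the others, fix the $l$ primes $p_i$ with $i\in J$, and $t$ of the corresponding $p_i'$. This leaves $O(P^{j(l+t)})$ vectors. Each of them lies in $Z(\FF_p)$ for only $O(1)$ primes $p\in(P,2P]$, because some equation of $Z$ takes a non-zero value at $c$. It therefore survives the other $l-t$ primes $p_i'$ with probability $\lesssim P^{t-l}$. The average number of survivors is $\lesssim T^{j+1}P^{(j-1)l}$, as required.

\subsection{A trilinear inequality}

Let $Y\gg 1$ and $q_1,q_2,q_3\in\mathbb N$, and let $u_i:\ZZ^N\to\CC$ have period $q_i$. Let $h_i$ range over the integer vectors with $|h_i|\leq Y/q_i$. For $y\in\ZZ^N$, let $\mathsf M_1(y)$ be the operator with kernel $u_1(y+q_2h_2+q_3h_3)$, and define $\mathsf M_2(y)$ and $\mathsf M_3(y)$ cyclically. In terms of the Schatten norms, put
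$$
[u_i]_s=\bigl(\E_{y\bmod q_i}\|\mathsf M_i(y)\|_{S_s}^s\bigr)^{1/s},\qquad [u_i]_\infty=\max_y\|\mathsf M_i(y)\|_\op.
$$
Note that $[u_i]_2=\|u_i\|_2$.

\begin{lemma}\label{l:tri}
Suppose that $1/s_1+1/s_2+1/s_3=1$, and that $q_i\ll Y$ whenever $s_i<\infty$. Then
$$
Y^{-N}\sum_{y\in\ZZ^N}w\Bigl(\frac{y+y_0}{Y}\Bigr)e(\vartheta\cdot y)u_1(y)u_2(y)u_3(y)\ll[u_1]_{s_1}[u_2]_{s_2}[u_3]_{s_3},
$$
uniformly in $y_0,\vartheta\in\RR^N$.
\end{lemma}

\begin{proof}
Replace $y$ by $y+q_1h_1+q_2h_2+q_3h_3$ and average over the $h_i$. We may then restrict to $|y+y_0|\leq 5Y$. Write $w$ as the integral of its Fourier transform. For fixed $y$, the average over the $h_i$ becomes the trace of a product of the three operators $\mathsf M_i(y)$ and three diagonal unitary operators. Apply H\"older's inequality for Schatten norms, and then H\"older's inequality in $y$.
\end{proof}

\subsection{Families of quadratic phases}

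Put $m_i=p_ip_i'$ and $m_I=\prod_{i\in I}m_i$, and let $L=m_1\cdots m_k\asymp B^2$. On the support of $w(x/B)$, the equation $F(x)=0$ is equivalent to $L\mid F(x)$. Hence
\begin{equation}\label{eq:congruence}
\Sigma=\frac{B^2}{L}\cdot B^{-N}\sum_{x\in\ZZ^N}w(x/B)\prod_{i=1}^k\bigl(\nu_{m_i}f_{p_i}\overline{f_{p_i'}}\bigr)(x).
\end{equation}
We shall expand the factors with $i$ in a set $\cI\subset\{1,\dots,k\}$, which contains the complement of $J$. Each of these factors will be a sum of $O(P^4)$ terms $v_i=e(\Theta_i)\phi_i$ with the following properties.
\begin{itemize}
\item[(i)] The quadratic form $\Theta_i$ has coefficients in $m_i^{-1}\ZZ$. If $\Theta_i$ and $\Theta_i'$ come from different terms, then $\nabla(\Theta_i-\Theta_i')(h)\in\ZZ^N$ for a proportion at most $P^{-\rho}$ of all $h\bmod m_i$.
\item[(ii)] The Fourier coefficients of $\phi_i$ have absolute sum $O(P^{C_2})$. If $i\notin J$, then $\phi_i$ has period $p_i$. If $i\in J$, it is a product of functions with periods $p_i$ and $p_i'$.
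\end{itemize}
For $i\notin\cI$, let $v_i$ be the whole factor. Write $\Theta$ for a choice of one term for each $i\in\cI$, and put
$$
S(\Theta)=B^{-N}\sum_xw(x/B)\prod_{i=1}^kv_i(x).
$$
For a non-empty set $I\subset\cI$, let $\M_I$ be the Hessian of $(L/m_I)\sum_{i\in I}\Theta_i$, and put $R=P^{\#I}$. We call $I$ \emph{minor} for $\Theta$ if $\#\cB(\M_I,R)<R^{N-2C_3}$. The \emph{depth} of $\Theta$ is the largest cardinality of a minor set, or $0$ if there is none. The next two lemmas show that few $\Theta$ have small depth, and that large depth forces cancellation.

\begin{lemma}\label{l:count}
There are $O(P^{8t+8})$ choices of $\Theta$ with depth $t$.
\end{lemma}

\begin{proof}
We may assume that $\#\cI\geq t+2$. Fix $I_0\subset\cI$ of cardinality $t+2$. It suffices to show that if $\Theta$ and $\Theta'$ have depth $t$ and agree on $I_0$, then they differ in at most $t$ places.

Suppose that they differ at each place of a set $I_1$ of cardinality $t+1$. The set $I=I_0\cup I_1$ is minor for neither of them. So with $R=P^{2t+3}$, some translate of $\cB(\M_I',R)$ meets $\cB(\M_I,R)$ in $\gg R^{N-4C_3}$ points. Taking differences gives $\gg R^{N-4C_3}$ vectors $|h|\leq 2R$ with $\|(\M_I-\M_I')h\|\leq 4/R$. The denominator of $\M_I-\M_I'$ divides $m_{I_1}$, which is $O(R/P)$. Hence $(\M_I-\M_I')h$ is integral. By (i) and the Chinese remainder theorem, this holds for only $O(R^NP^{-\rho(t+1)})$ vectors. Thus $\rho(t+1)\leq 4C_3(2t+3)$, contrary to $\rho>12C_3$.
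\end{proof}

\begin{lemma}\label{l:decay}
Put $\sigma_i=\|v_i\|_2$ for $i\in J$, and $\sigma_i=\|v_i\|_1$ for $i\notin J$. If $I$ is empty or minor for $\Theta$, then
$$
S(\Theta)\lesssim P^{-170\#I}\prod_{i\notin I}\sigma_i.
$$
\end{lemma}

\begin{proof}
Put
$$
d=\prod_{i\notin I\cup J}p_i,\qquad q_1=\prod_{i\in J\setminus I}p_i,\qquad q_2=\prod_{i\in J\setminus I}p_i',\qquad q_3=m_I.
$$
Write $x=x_0+dy$ and $Y=B/d$. For $i\notin I\cup J$, the function $v_i(x_0+dy)$ is $v_i(x_0)$ times a linear phase in $y$. The product over $J\setminus I$ factors as $u_1(y)u_2(y)$, with periods $q_1$ and $q_2$, and $\|u_1\|_2\|u_2\|_2=\prod_{i\in J\setminus I}\sigma_i$. Let $u_3$ be the product over $I$.

We have $Y/q_1\asymp Y/q_2\asymp P^{\#I}$ and $d^2q_1q_2=L/m_I$. Expand the $\phi_i$ with $i\in I$ in Fourier series. Each resulting term of the kernel of $\mathsf M_3(y)$ is a multiple of $e(h_2\cdot\M_Ih_1)$, up to unimodular functions of $h_1$ and of $h_2$. By (ii) and \eqref{eq:weyl}, we have $[u_3]_\infty\lesssim P^{(C_2-C_3)\#I}$. Apply Lemma \ref{l:tri} with the exponents $(2,2,\infty)$, and average over $x_0$ modulo $d$.
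\end{proof}

\subsection{Types (C) and (D)}

\subsubsection*{Type (C)}
Take $\cI=\{1,\dots,k\}$. Let $Q_p$ be an integral lift of the form attached to $p$, and recall that $\nu_{m_i}=\sum_{a\bmod m_i}e_{m_i}(aF)$. Write $p=p_i$ and $p'=p_i'$. If $p\neq p'$, the terms are
$$
\Theta_i=\frac{aF}{pp'}+\frac{uQ_p}{p}-\frac{u'Q_{p'}}{p'},\qquad \phi_i=\phi_{p,u}\overline{\phi_{p',u'}},
$$
and $\sigma_i\ll 1/P$. If $p=p'$, they are
$$
\Theta_i=\frac{aF}{p^2}+\frac{vQ_p}{p},\qquad \phi_i=\sum_{u-u'=v}\phi_{p,u}\overline{\phi_{p,u'}},
$$
with $v\in\FF_p$, and $\sigma_i\ll 1$. Property (i) holds because $F$ is non-singular and $Q_p\in\mathcal U(\FF_p)$. Property (ii) follows from Cauchy's inequality. By Lemmas \ref{l:count} and \ref{l:decay}, the terms of depth $t$ contribute
$$
\lesssim P^{8t}\cdot P^{-170t}\cdot P^{t-l}\leq P^{-l}
$$
to $\Sigma$. This proves \eqref{eq:goal}.

\subsubsection*{Type (D)}
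Here $f_p\ll 1$. In each factor $|\E_{p\in\cP_i}f_p|^2$ of Proposition \ref{p:moment}, we may therefore increase the diagonal terms $|f_p|^2$ to a constant before expanding the product. So it suffices to prove \eqref{eq:goal} with the factors for $i\notin J$ omitted. In \eqref{eq:congruence} these factors become $\nu_{m_i}$. We take $\cI$ to be the complement of $J$, with $\Theta_i=aF/p_i^2$ and $\phi_i=1$.

For $i\in J$ we have $\sigma_i\ll P$. The terms of depth $t\geq l/80$ thus contribute $\lesssim P^{8t-170t+l}\leq P^{-l}$. There are $\lesssim P^{l/10}$ other terms, and so it remains to prove that
\begin{equation}\label{eq:last}
S(\Theta)\lesssim P^{-11l/10}
\end{equation}
for every $\Theta$. This is trivial if $l<88$. Otherwise write $l=44b+l_0$, with $b\geq 2$ and $0\leq l_0<44$, and put $R=P^b$.

Let $d=\prod_{i\notin J}p_i$, and write $x=x_0+dy$ and $Y=B/d\asymp P^l$. As before, the factors with $i\notin J$ give a linear phase in $y$. Divide the $2l$ primes that belong to $J$ into products $q_1$ and $q_2$ of $43b$ primes each, and a product $q_3$ of $2b+2l_0$ primes. All three are $O(Y)$. Let $u_1,u_2,u_3$ be the corresponding functions of $y$. Each is a product of functions $g_p(x_0+dy)$, where $g_p$ is $\nu_pf_p$ or its conjugate. We apply Lemma \ref{l:tri} with the exponents $(4,4,2)$, noting that $[u_3]_2\lesssim R$.

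Define $A_{u_1}$ modulo $q_1$ by the same formula as before. Parseval's identity gives
$$
[u_1]_4^4=\E_{h_2,h_2'}\sum_{c\bmod q_1}\bigl|A_{u_1}(q_2(h_2-h_2'),\bar q_3c)\bigr|^2\,\bigl|\E_{h_3}e_{q_1}(c\cdot h_3)\bigr|^2.
$$
Both $Y/q_2$ and $q_1q_3/Y$ have order $P^{l_0}R$. For $|c|\leq q_1/2$, the last factor is therefore $\lesssim\prod_i(1+|c_i|/R)^{-2}$. Also, each value of $h_2-h_2'$ has probability $O(R^{-N})$. By the Chinese remainder theorem there are units $s_p,t_p$ such that
$$
[u_1]_4^4\lesssim R^{-N}\max_{\square}\sum_{(h,c)\in\square}\ \prod_{p\mid q_1}|A_{g_p}(s_ph,t_pc)|^2,
$$
where $\square$ runs over the cubes of side $R$ in $\ZZ^{2N}$.

Split the primes dividing $q_1$ into $43$ groups of $b$. The product of each group exceeds $R$, so the points of $\square$ are distinct modulo this product. H\"older's inequality now gives
$$
[u_1]_4^4\lesssim R^{-N}\prod_{p\mid q_1}\Bigl(\sum_{z\in\FF_p^{2N}}|A_{g_p}(z)|^{86}\Bigr)^{1/43}.
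$$
We have $A_{g_p}\ll p$ and $\sum_z|A_{g_p}(z)|^2\ll p^{N+2}$. By (D), the inner sum is
$$
\ll p^{-504/5}\cdot p^{N+2}+p^{86}\cdot p^{N-200}\ll p^{N-494/5}.
$$
Hence $[u_1]_4^4\lesssim R^{-494/5}$, and the same holds for $u_2$. It follows that
$$
S(\Theta)\lesssim R^{1-247/5}=(P^{44b})^{-11/10},
$$
which gives \eqref{eq:last}. This completes the proof of Proposition \ref{p:moment}, and so of Theorem \ref{t:thin}. \qed

\end{document}
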